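\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\g}{\mathfrak g}
\newcommand{\n}{\mathfrak n}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fu}{\mathfrak u}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\OO}{\mathbb O}
\newcommand{\tO}{\widetilde{\mathbb O}}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\sC}{\mathsf C}
\newcommand{\sr}{\mathsf r}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\GL}{GL}

\begin{document}

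\title[Nilpotent orbits in positive characteristic]{Singularities of nilpotent orbit closures in positive characteristic: the case of good primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an analog of the Hinich--Panyushev theorem in every good characteristic: the normalization of the closure of any nilpotent orbit is Frobenius split, strongly $F$-regular and Gorenstein, and its ring of functions has a good filtration. The same holds for equivariant covers of orbits. We deduce that nef line bundles on symplectic resolutions of these varieties have no higher cohomology. In particular, this is true for all dominant line bundles on the cotangent bundle of any partial flag variety. This extends results of Mehta--van der Kallen, Kumar--Lauritzen--Thomsen and Tange to all types, all orbits and all parabolic subgroups.

The splitting is a power of the Pfaffian of a Poisson bivector on a conjugacy class in the group. The main point is that the inverse of this bivector is a logarithmic $2$-form.
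\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $G$ be a reductive group over an algebraically closed field $k$, and let $\OO$ be a nilpotent orbit in its Lie algebra $\g$. The closure of $\OO$ need not be normal. In characteristic $0$, however, its normalization $\Spec k[\OO]$ has very mild singularities, and much of the theory of nilpotent orbits depends on this. The proof uses the Grauert--Riemenschneider vanishing theorem, which is false in characteristic~$p$.

The usual substitute is Frobenius splitting. It has been carried out for all orbits of $\GL_n$ in \cite{MvdK}, and for cotangent bundles of flag varieties in \cite{KLT}. In both cases one splits a vector bundle over a flag variety that is built from the nilradical of a parabolic subalgebra. Outside type $A$, many orbits do not arise from such bundles.

In this paper we split the orbit itself, with no reference to a resolution. The construction is the same for all orbits and all types other than $A$. We then show that for a nilpotent orbit a splitting automatically implies strong $F$-regularity, and this gives the vanishing theorems.

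\subsection{The picture in characteristic $0$}
Hinich \cite{Hi} and Panyushev \cite{Pa} proved that $\Spec k[\OO]$ is Gorenstein and has rational singularities. A closely related fact (see \cite{Br}) is that for every parabolic subgroup $P$ and every dominant, that is nef, line bundle $\cL$ on $G/P$, one has
\begin{equation}\label{eq:van}
 H^i(T^*(G/P),\cL)=\bigoplus_{j\ge0}H^i(G/P,\Sym^j\mathcal T_{G/P}\otimes\cL)=0\qquad(i>0).
\end{equation}
By reduction modulo $p$ one gets analogous statements when $p$ exceeds an unspecified bound depending on~$G$. The problem is to prove them for all \emph{good} primes. Recall that the primes which are not good are $2$ in types $B,C,D$; $2,3$ in types $G_2,F_4,E_6,E_7$; and $2,3,5$ in type~$E_8$.

\subsection{Nilpotent orbits in characteristic $p$}
For $\GL_n$, Donkin \cite{Do} proved that orbit closures are normal and that their rings of functions have good filtrations. Mehta and van der Kallen \cite{MvdK} proved that they are Frobenius split and have rational singularities.

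For general $G$ and good $p$, Kumar, Lauritzen and Thomsen \cite{KLT} split $T^*(G/P)$. They proved \eqref{eq:van} when $P$ is a Borel subgroup, and for arbitrary $P$ when $\cL$ is ample. This leaves out the case $\cL=\cO$, which is the one that controls singularities. Tange \cite{Ta} proved \eqref{eq:van} for all $P$ and all dominant $\cL$ when $G=\GL_n$. Normality of particular orbit closures was studied in \cite{Th,XS}. We refer to \cite[Chapter~5]{BK} for an account of the subject and its open questions. As far as we know, outside type $A$ neither \eqref{eq:van} nor the splitting or the Cohen--Macaulay property of $k[\OO]$ was known in general.

\subsection{Main result}
From now on $k$ has characteristic $p>0$, and we assume that
\begin{equation}\label{eq:hyp}\tag{$*$}
 \begin{gathered}
 \text{either $G=\GL_n$, or $G$ is simple, simply connected,}\\
 \text{not of type $A$, and $p$ is good for $G$.}
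 \end{gathered}
\end{equation}
By a \emph{cover} of the nilpotent orbit $\OO=G/G_e$ we mean a variety $\tO=G/H$ with $G_e^\circ\subset H\subset G_e$. Its ring of functions $k[\tO]$ is the integral closure of $k[\overline\OO]$ in $k(\tO)$.

\begin{thm}\label{main}
Let $\tO$ be a cover of a nilpotent orbit in $\g$, and put $R=k[\tO]$.
\begin{enumerate}
\item The ring $R$ is Frobenius split, and has a good filtration as a $G$-module.
\item The ring $R$ is strongly $F$-regular and Gorenstein. In particular, it is Cohen--Macaulay.
\item Let $X\to\Spec R$ be a projective birational morphism from a smooth variety with trivial canonical bundle, for instance a symplectic resolution. Then $X$ is Frobenius split, and $H^i(X,\cL)=0$ for all $i>0$ and all line bundles $\cL$ that are nef over $\Spec R$.
\end{enumerate}
\end{thm}

Strongly $F$-regular rings are $F$-rational, hence pseudo-rational \cite{Sm1}. Thus part (2) is a characteristic $p$ form of the Hinich--Panyushev theorem. Part (3) has the following consequence.

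\begin{cor}\label{cor}
The vanishing \eqref{eq:van} holds for every connected reductive group in good characteristic, every parabolic subgroup $P$, and every dominant line bundle $\cL$ on $G/P$.
\end{cor}

\subsection{Logarithmic forms}
A rational top form without zeros on a smooth variety defines a splitting if it is fixed by the Cartier operator. The obvious top form on $\OO$ is the Liouville form of the Kirillov--Kostant symplectic structure. For $\OO\ne0$ it is not fixed, since it has nonzero weight under dilations.

We therefore use a Springer isomorphism to replace $\OO$ by a unipotent conjugacy class. The intersection of a conjugacy class with the big cell carries another symplectic form $\Omega$. We show that the pullback of $\Omega$ to $G$ is a sum of forms $\dlog a\wedge\dlog b$. This follows from Steinberg's presentation of $G(F)$, where $F$ is a function field. The Liouville form of $\Omega$ is then fixed by the Cartier operator.

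\subsection{The Poisson bivector}
It remains to see that this Liouville form has no zeros outside the big cell. The reason is that the inverse of $\Omega$ extends to a regular bivector $\Pi$ on the whole class.

These objects are known in characteristic $0$. The bivector is that of Semenov-Tian-Shansky \cite{STS}; see also \cite{EL}. The form $\Omega$ is obtained from the $2$-form on a conjugacy class of \cite{GHJW,AMM} by subtracting a form on the big cell, as in \cite{ABM}. The relation between forms of this kind and $K_2$ appears in \cite{BD,FG}, and logarithmic expressions for them are used in \cite{Me}. The idea of using Pfaffians of Poisson structures as anticanonical sections, and as candidates for splittings, is due to J.-H.~Lu and her collaborators. We give direct proofs, valid in characteristic $p$, of the identities that we need.

\subsection{The final step}
If $R$ were split but not strongly $F$-regular, the trace map attached to the Kirillov--Kostant volume form would induce a nonzero map on some boundary orbit. By equivariance, this map would be proportional to the trace map of that orbit. But the weight of the trace map under dilations determines the dimension of the orbit, so this is impossible.

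\subsection{Further and related research}
We list some things that are not proved here.
\begin{itemize}
\item The theorem concerns normalizations. It does not decide which orbit closures are normal.
\item We prove $H^i(X,\cO)=0$ for resolutions with trivial canonical bundle. We make no claim about other resolutions, such as the Jacobson--Morozov resolution of an orbit that is not even.
\item We do not treat bad primes, where the standard facts of \S\ref{ss:facts} can fail.
\end{itemize}

\section{Frobenius splittings and differential forms}

\subsection{The Cartier operator}\label{ss:cartier}
We recall some facts from \cite[\S1.3]{BK}. Let $F$ be a finitely generated field over $k$. The Cartier operator $\sC$ is an additive map from closed forms in $\Omega^j_F=\Omega^j_{F/k}$ to $\Omega^j_F$. It satisfies $\sC(f^p\alpha)=f\,\sC(\alpha)$, commutes with pullbacks, and fixes every form $\dlog a_1\wedge\dots\wedge\dlog a_j$.

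An additive endomorphism $\phi$ of a ring, or of a structure sheaf, is \emph{$p^{-e}$-linear} if $\phi(f^{p^e}h)=f\phi(h)$. A \emph{Frobenius splitting} is a $p^{-1}$-linear map with $\phi(1)=1$.

Let $X$ be a smooth irreducible variety. For a nonzero rational top form $\nu$, put
\[
 \Tr_\nu(f)=\sC(f\nu)/\nu,\qquad f\in k(X).
\]
The rule $c\,\nu^{1-p}\mapsto\Tr_\nu(c\,\cdot\,)$ does not depend on $\nu$. It identifies $H^0(X,\omega_X^{1-p})$ with the set of $p^{-1}$-linear endomorphisms of $\cO_X$, compatibly with automorphisms and \'etale pullbacks. If $\nu$ is regular and nowhere vanishing, then every $p^{-e}$-linear endomorphism of $\cO_X$ has the form
\begin{equation}\label{eq:gen}
 f\mapsto \Tr_\nu^e(cf)\quad\text{for a unique }c\in k[X].
\end{equation}

\subsection{Logarithmic $2$-forms and Pfaffians}
Denote by $L_F\subset\Omega^2_F$ the subgroup generated by the forms $\dlog a\wedge\dlog b$ with $a,b\in F^\times$. It is an $\mathbb F_p$-vector space. Its elements will be called \emph{logarithmic}.

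An element $\beta$ of the exterior square of a locally free module has divided powers $\beta^{[d]}$, whose coordinates are the $2d\times2d$ Pfaffians of $\beta$. They are defined for all $d$, including $d\ge p$, and are functorial. One has
\begin{equation}\label{eq:pd}
 (\beta+\gamma)^{[d]}=\sum_i\beta^{[i]}\wedge\gamma^{[d-i]},\qquad (v\wedge w)^{[i]}=0\quad(i\ge2).
\end{equation}

\begin{prop}\label{prop:pf}
Let $X$ be a smooth irreducible variety of dimension $2d$, and let $\Pi$ be a regular bivector on $X$ which is generically nondegenerate, with inverse $\Omega$. Suppose that $\Omega$ becomes logarithmic over a finitely generated separable extension $F$ of $k(X)$. Then the section $(\Pi^{[d]})^{p-1}$ of $\omega_X^{1-p}$ is a Frobenius splitting of $X$.
\end{prop}

\begin{proof}
Put $\mu=\Omega^{[d]}$. By \eqref{eq:pd}, the image of $\mu$ in $\Omega^{2d}_F$ is a sum of products of forms $\dlog a$, so it is fixed by $\sC$. The map $\Omega^{2d}_{k(X)}\to\Omega^{2d}_F$ is injective by separability. Hence $\sC(\mu)=\mu$. Since $\Pi^{[d]}=\pm\mu^{-1}$, the regular section $(\Pi^{[d]})^{p-1}$ equals $\mu^{1-p}$. The corresponding map is $\Tr_\mu$, and $\Tr_\mu(1)=1$.
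\end{proof}

\subsection{Strong $F$-regularity}\label{ss:freg}
A finitely generated $k$-domain $R$ is \emph{strongly $F$-regular} if for every nonzero $c\in R$ there are $e\geq1$ and a $p^{-e}$-linear map $\phi\colon R\to R$ with $\phi(c)=1$. Such rings are normal, Cohen--Macaulay and $F$-rational \cite{HH}.

We will use the \emph{test ideal} of $R$; see \cite{Sc}. It is the smallest nonzero ideal that is carried into itself by all $p^{-e}$-linear maps $R\to R$, for all $e$. This ideal exists, and it equals $R$ if and only if $R$ is strongly $F$-regular. By its definition, it is stable under all automorphisms of~$R$.

\subsection{Canonical splittings}\label{ss:can}
Let $G$ be semisimple and simply connected, with a maximal torus $T$, a choice of simple roots, and root subgroups $x_\alpha$. Let $X$ be a smooth $G$-variety. A splitting $\phi\in H^0(X,\omega_X^{1-p})$ is \emph{canonical} if it is $T$-invariant and, for each simple root $\alpha$, the section $x_\alpha(s)\cdot\phi$ is a polynomial in $s$ of degree at most $p-1$; see \cite[\S4.1]{BK}.

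\begin{thm}[Mathieu \cite{Ma}; see {\cite[Theorem~4.2.6]{BK}}]\label{thm:mathieu}
If $X$ has a canonical splitting, then the $G$-module $H^0(X,\cL)$ has a good filtration for every $G$-linearized line bundle $\cL$ on $X$.
\end{thm}

\section{Conjugacy classes and nilpotent orbits}

\subsection{Standard facts}\label{ss:facts}
Under the assumption \eqref{eq:hyp} the following statements hold; see \cite{SS,BR,Ja}.
\begin{enumerate}
\renewcommand{\theenumi}{F\arabic{enumi}}
\item\label{F1} The Lie algebra $\g$ has a nondegenerate invariant symmetric bilinear form $\la\,,\ra$ defined over $\mathbb F_p$.
\item\label{F2} The scheme-theoretic centralizers in $G$ of elements of $G$ and of $\g$ are smooth.
\item\label{F3} There is a $G$-equivariant isomorphism from the variety of unipotent elements of $G$ to the variety of nilpotent elements of $\g$ (a Springer isomorphism).
\item\label{F4} There are finitely many nilpotent orbits. For each nilpotent $e$ there is a cocharacter $\tau$ of $G$ with $\Ad_{\tau(t)}e=t^2e$.
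\end{enumerate}
In (\ref{F1}) one takes the trace form for $\GL_n$. In the other cases one takes the reduction of the normalized Killing form on the Chevalley lattice, whose discriminant is divisible only by bad primes.

By (\ref{F1}) and (\ref{F2}), the Kirillov--Kostant form $([\xi,e],[\xi',e])\mapsto\la e,[\xi,\xi']\ra$ on a nilpotent orbit is nondegenerate. In particular, nilpotent orbits have even dimension.

\subsection{Covers of orbits}\label{ss:covers}
Let $H\subset G_e$ be a closed subgroup scheme of the same dimension as $G_e$. Since $G_e$ is smooth, $H$ contains $G_e^\circ$. Therefore
\begin{equation}\label{eq:etale}
 \begin{gathered}
 \text{a $G$-orbit that maps equivariantly onto a nilpotent orbit}\\
 \text{of the same dimension is a cover of it, and the map is \'etale.}
 \end{gathered}
\end{equation}

Let $\tO=G/H$ be a cover of an orbit $\OO$ of dimension $2d$, and let $Y$ be the normalization of $\overline\OO$ in $k(\tO)$. The preimage of $\OO$ in $Y$ is $\tO$. Its complement is a finite union of $G$-orbits, and has codimension at least $2$. Hence $Y=\Spec k[\tO]$.

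The cocharacter $\tau$ of (\ref{F4}) normalizes $G_e$ and acts trivially on $G_e/G_e^\circ$, so it normalizes $H$. The formula $t\cdot gH=g\tau(t)H$ therefore defines an action of $\Gm$ on $\tO$, and so on $Y$. It commutes with $G$ and lifts multiplication by $t^2$ on $\overline\OO$. We say that a function or form $\alpha$ has \emph{weight} $w$ if $t^*\alpha=t^w\alpha$.

The pullback to $\tO$ of the $d$-th divided power of the Kirillov--Kostant form will be called the \emph{volume form} of $\tO$. It is nowhere vanishing and $G$-invariant, and has weight~$2d$.

\section{A central extension by $2$-forms}\label{sec:ext}

In this section $G$ is simple, simply connected and not of type $A$, and $p$ is good. In particular, $p$ is odd and the rank of $G$ is at least $2$. We fix a split form of $G$ over $\mathbb F_p$, opposite Borel subgroups $B^\pm=TU^\pm$, and the decomposition $\g=\n^-\oplus\ft\oplus\n^+$. By $T$-invariance of the bilinear form, $\n^\pm$ is orthogonal to $\ft\oplus\n^\pm$.

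\subsection{The cocycle}
Let $F$ be a finitely generated field over $k$. For $g\in G(F)$ we have the Maurer--Cartan forms $\theta(g)=g^{-1}dg$ and $\bar\theta(g)=dg\,g^{-1}$ in $\g\otimes\Omega^1_F$. For $\g$-valued $1$-forms $\alpha,\beta$, let $\la\alpha\wedge\beta\ra$ be the $2$-form
\[
 (\xi,\xi')\mapsto\la\alpha(\xi),\beta(\xi')\ra-\la\alpha(\xi'),\beta(\xi)\ra .
\]
Define
\[
 b(g,h)=\la\theta(g)\wedge\bar\theta(h)\ra\in\Omega^2_F .
\]
The identities $\theta(gh)=\Ad_h^{-1}\theta(g)+\theta(h)$ and $\bar\theta(hl)=\bar\theta(h)+\Ad_h\bar\theta(l)$ give
\[
 b(g,h)+b(gh,l)=b(g,hl)+b(h,l).
\]
Thus $b$ is a $2$-cocycle. It vanishes if one of its arguments lies in $G(k)$. Also $b(g,g^{-1})=-\la\theta(g)\wedge\theta(g)\ra=0$, because the bilinear form is symmetric.

\subsection{Trivialization modulo logarithmic forms}

\begin{prop}\label{prop:sigma}
There is a map $\sigma\colon G(F)\to\Omega^2_F/L_F$ such that
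\begin{equation}\label{eq:sigma}
 \sigma(gh)=\sigma(g)+\sigma(h)+b(g,h),
\end{equation}
and $\sigma$ vanishes on $G(k)$, on $U^+(F)$ and on $B^-(F)$.
\end{prop}

\begin{proof}
Let $\widehat G$ be the set $G(F)\times\Omega^2_F/L_F$ with the product
\[
 (g,\beta)(h,\gamma)=(gh,\ \beta+\gamma+b(g,h)).
\]
A map satisfying \eqref{eq:sigma} is the same as a homomorphism $g\mapsto(g,\sigma(g))$ from $G(F)$ to $\widehat G$.

By Steinberg's theorem \cite[\S6, Theorem~8]{St}, the group $G(F)$ has the following presentation. The generators are $x_\alpha(a)$, for roots $\alpha$ and $a\in F$. The relations are:
\begin{itemize}
\item[(A)] $x_\alpha(a)x_\alpha(a')=x_\alpha(a+a')$;
\item[(B)] the Chevalley commutator formula for $x_\alpha(a)$ and $x_\beta(a')$, where $\alpha+\beta\ne0$;
\item[(C)] $h_\alpha(a)h_\alpha(a')=h_\alpha(aa')$ for $a,a'\in F^\times$.
\end{itemize}
Here $h_\alpha(a)=w_\alpha(a)w_\alpha(-1)$ and $w_\alpha(a)=x_\alpha(a)x_{-\alpha}(-a^{-1})x_\alpha(a)$. We check that the elements $(x_\alpha(a),0)\in\widehat G$ satisfy these relations.

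Each relation (A) or (B) takes place in $U(F)$, where $U$ is the maximal unipotent subgroup attached to some system of positive roots. The Lie algebra of $U$ is isotropic, so $b$ vanishes on $U(F)\times U(F)$. Hence $n\mapsto(n,0)$ is a homomorphism on $U(F)$, and the relation lifts.

The Maurer--Cartan forms of all partial products of the word $h_\alpha(a)$ are multiples of $da$. So the value of this word in $\widehat G$ is $(h_\alpha(a),0)$. Let $H_\alpha\in\ft$ be the differential of the coroot $h_\alpha$. Then
\begin{equation}\label{eq:torus}
 b(h_\alpha(a),h_\beta(a'))=\la H_\alpha,H_\beta\ra\,\dlog a\wedge\dlog a' .
\end{equation}
This form lies in $L_F$, since $\la H_\alpha,H_\beta\ra\in\mathbb F_p$. Taking $\beta=\alpha$, we see that (C) lifts.

We obtain a map $\sigma$ that satisfies \eqref{eq:sigma} and vanishes on all $x_\alpha(a)$ and $h_\alpha(a)$. It vanishes on $G(k)$ and on $U^\pm(F)$, because these groups are generated by root elements and $b$ vanishes on each of them. It vanishes on $T(F)$ by \eqref{eq:torus}, because the $h_\alpha(a)$ generate $T(F)$. Finally, $b(n,t)=0$ for $n\in U^-(F)$ and $t\in T(F)$, so $\sigma$ vanishes on $B^-(F)$.
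\end{proof}

\section{Proof of Theorem~\ref{main}}

\subsection{Outline of the argument}
For $G=\GL_n$ the centralizers are connected, so there are no nontrivial covers, and part (1) of the theorem is contained in \cite{Do,MvdK}. For the other groups we deduce it from the following statement.

\begin{prop}\label{prop:class}
Let $G$ and $p$ be as in Section~\ref{sec:ext}. Then every conjugacy class $K\subset G$ has a canonical Frobenius splitting.
\end{prop}

Indeed, by (\ref{F3}) the orbit $\OO$ is $G$-isomorphic to a conjugacy class. A canonical splitting of $\OO$ pulls back to a canonical splitting of the \'etale cover $\tO$. Taking global sections gives a splitting of $R$, and Theorem~\ref{thm:mathieu} gives the good filtration.

We construct the splitting of $K$ in \S\ref{ss:split} and check that it is canonical in \S\ref{ss:canon}. Parts (2) and (3) of the theorem are deduced from part (1) in \S\ref{ss:reg} and \S\ref{ss:res}, for all groups satisfying \eqref{eq:hyp}.

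\subsection{Construction of the splitting}\label{ss:split}
For $v\in\g$ write $v=v_-+v_0+v_+$ according to $\g=\n^-\oplus\ft\oplus\n^+$. Put
\[
 \sr v=v_+-v_-,\qquad v^\pm=\tfrac12(v\pm\sr v)=v_\pm+\tfrac12v_0 .
\]
The operator $\sr$ is skew-symmetric, and $v=v^++v^-$.

For $x\in K$ let $\g_x=\ker(1-\Ad_x)$. By (\ref{F2}), the action of $G$ identifies $T_xK$ with $\g/\g_x$. Hence
\[
 T^*_xK=\g_x^\perp=(1-\Ad_x)\g .
\]
These spaces form vector bundles on $K$, and $1-\Ad_x$ is an isomorphism of vector bundles $\g/\g_x\to\g_x^\perp$. For $\zeta\in\g_x^\perp$, the element $\zeta^-+\Ad_x\zeta^+=\zeta-(1-\Ad_x)\zeta^+$ lies in $\g_x^\perp$. So there is a morphism of vector bundles $\Pi\colon T^*K\to TK$, regular on all of $K$, defined by
\begin{equation}\label{eq:Pi}
 (1-\Ad_x)\,\Pi(\zeta)=\zeta^-+\Ad_x\zeta^+ .
\end{equation}

Let $K^\circ$ be the intersection of $K$ with the big cell $B^-U^+$. It is open, and it is nonempty because $K$ meets $B^+$. Fix $u\in K$, and consider the smooth surjection
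\[
 q\colon G\to K,\qquad g\mapsto x=gug^{-1}.
\]
On $q^{-1}(K^\circ)$ we can write $x=yn$, where $y$ and $n$ are morphisms to $B^-$ and $U^+$. We regard $g,x,y,n$ as points of $G$ over $F=k(G)$, and put
\[
 \widetilde\Omega=\tfrac12\bigl(b(y,n)-b(gu,g^{-1})\bigr).
\]

\begin{lem}\label{lem:log}
The form $\widetilde\Omega$ is logarithmic.
\end{lem}

\begin{proof}
We compute $\sigma(x)$ in two ways using Proposition~\ref{prop:sigma}. Since $u\in G(k)$, we have $\sigma(gu)=\sigma(g)$. Since $b(g,g^{-1})=0$, we have $\sigma(g)+\sigma(g^{-1})=0$. Hence $\sigma(x)=b(gu,g^{-1})$. On the other hand, $\sigma(y)=\sigma(n)=0$ gives $\sigma(x)=b(y,n)$. So $2\widetilde\Omega\in L_F$, and $2$ is invertible in $\mathbb F_p$.
\end{proof}

\begin{lem}\label{lem:inv}
We have $\widetilde\Omega=q^*\Omega$ for a nondegenerate $2$-form $\Omega$ on $K^\circ$. The inverse of the map $\xi\mapsto\Omega(\xi,\cdot)$ is $\Pi|_{K^\circ}$.
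\end{lem}

\begin{proof}
We identify tangent vectors to $G$ at $g$ with elements $\xi\in\g$ by means of $\bar\theta(g)$. Then $dq$ is the projection $\g\to\g/\g_x$, and the value of $\bar\theta(x)$ on $\xi$ is $(1-\Ad_x)\xi$. Put
\[
 a=\Ad_y^{-1}\xi,\qquad c=\Ad_n\xi,\qquad v=a-c=\Ad_y^{-1}(1-\Ad_x)\xi ,
\]
and define $a',c',v'$ in the same way from a second vector $\xi'$.

We have $b(gu,g^{-1})=-\la\Ad_u^{-1}\theta(g)\wedge\theta(g)\ra$, and $\theta(g)$ takes the value $\Ad_g^{-1}\xi$ on $\xi$. Therefore
\[
 b(gu,g^{-1})(\xi,\xi')=\la\Ad_x\xi,\xi'\ra-\la\xi,\Ad_x\xi'\ra=\la c,a'\ra-\la a,c'\ra=-\la v,a'+c'\ra .
\]
The last equality holds because $\la a,a'\ra=\la\xi,\xi'\ra=\la c,c'\ra$.

Next, $\Ad_y^{-1}\bar\theta(x)=\theta(y)+\bar\theta(n)$. So the values of $\theta(y)$ and $\bar\theta(n)$ on $\xi$ are $v_-+v_0$ and $v_+$, and
\[
 b(y,n)(\xi,\xi')=\la v_-,v'_+\ra-\la v'_-,v_+\ra=-\la\sr v,a'-c'\ra .
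\]
Combining the two formulas, we get
\begin{equation}\label{eq:Om}
 \widetilde\Omega(\xi,\xi')=\la v^-,a'\ra+\la v^+,c'\ra=\la\zeta,\xi'\ra,\qquad \zeta=\Ad_yv^-+\Ad_n^{-1}v^+ .
\end{equation}
This expression depends on $g$ only through $x$. It vanishes for $\xi\in\g_x$, since then $v=0$. As it is alternating, it defines a $2$-form $\Omega$ on $K^\circ$, and $\zeta\in\g_x^\perp$ is the covector $\Omega(\xi,\cdot)$.

The two summands of $\zeta$ in \eqref{eq:Om} lie in $\n^-\oplus\ft$ and in $\ft\oplus\n^+$, and each has $\ft$-component $\frac12v_0$. Hence they are $\zeta^-$ and $\zeta^+$. It follows that
\[
 \zeta^-+\Ad_x\zeta^+=\Ad_y(v^-+v^+)=(1-\Ad_x)\xi .
\]
By \eqref{eq:Pi}, this says that $\Pi(\Omega(\xi,\cdot))=\xi$ in $\g/\g_x$.
\end{proof}

By Lemma~\ref{lem:inv}, $K$ has even dimension $2d$, and $\Pi$ is alternating on $K^\circ$, hence everywhere. So $\Pi$ is a regular bivector on $K$. The extension $F/k(K)$ is separable because $q$ is smooth. By Lemma~\ref{lem:log} and Proposition~\ref{prop:pf},
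\[
 \phi=(\Pi^{[d]})^{p-1}
\]
is a Frobenius splitting of $K$.

\subsection{The splitting is canonical}\label{ss:canon}
Formula \eqref{eq:Pi} can be rewritten as
\[
 \Pi(\zeta)=(1-\Ad_x)^{-1}\zeta-\tfrac12\zeta-\tfrac12\sr\zeta\quad\text{in }\g/\g_x .
\]
The first two terms are $G$-equivariant. So translating $\Pi$ by an element $h\in G$ replaces $\sr$ by $\Ad_h\sr\Ad_h^{-1}$. In particular, $\Pi$ and $\phi$ are $T$-invariant.

Let $\alpha$ be a simple root, with root vectors $E_{\pm\alpha}$, and let $\mathfrak s$ be the span of $E_\alpha$, $H_\alpha$ and $E_{-\alpha}$. Let $\fu^\pm$ be the sum of the root spaces in $\n^\pm$ other than $kE_{\pm\alpha}$, and let $\ft_\alpha\subset\ft$ be the kernel of $\alpha$. Since $p$ is odd,
\[
 \g=\fu^+\oplus\fu^-\oplus\ft_\alpha\oplus\mathfrak s .
\]
The element $h=x_\alpha(s)$ preserves each summand. The operator $\sr$ acts on them by $1$, $-1$, $0$ and $\frac12\ad H_\alpha$, respectively. As $\Ad_hH_\alpha=H_\alpha-2sE_\alpha$, the difference $\Ad_h\sr\Ad_h^{-1}-\sr$ is $-s\ad E_\alpha$ on $\mathfrak s$ and zero on the other summands.

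This difference is $s$ times a fixed skew-symmetric operator of rank $2$. Consequently
\[
 x_\alpha(s)\cdot\Pi=\Pi+s\,\eta_1\wedge\eta_2
\]
for two vector fields $\eta_1,\eta_2$ on $K$ that do not depend on $s$. By \eqref{eq:pd}, the section $x_\alpha(s)\cdot\Pi^{[d]}$ has degree at most $1$ in $s$. Hence $x_\alpha(s)\cdot\phi$ has degree at most $p-1$. This proves Proposition~\ref{prop:class} and part (1) of the theorem.

\subsection{From splitting to strong $F$-regularity}\label{ss:reg}
We use the notation of \S\ref{ss:covers}, so that $Y=\Spec R$ has dimension $2d$. Let $\nu$ be the volume form of $\tO$. Since $\sC$ commutes with automorphisms, we have
\begin{equation}\label{eq:wt}
 \text{if $f$ has weight $w$, then $\Tr_\nu(f)$ is zero or has weight }\frac{w+2d}{p}-2d .
\end{equation}
By part (1) and \eqref{eq:gen}, there is $f\in R$ with $\Tr_\nu(f)=1$. By \eqref{eq:wt}, we may replace $f$ by its component of weight $2d(p-1)$.

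Suppose that the test ideal $J$ is not equal to $R$, and let $\mathfrak q$ be a minimal prime over $J$. We claim that
\begin{equation}\label{eq:compat}
 \Tr_\nu(\mathfrak q)\subset\mathfrak q .
\end{equation}
First, $J$ is radical: if $h^p\in J$, then $h=\Tr_\nu(fh^p)\in J$. So we can choose $h\notin\mathfrak q$ with $h\mathfrak q\subset J$. For $a\in\mathfrak q$ we then have $h\Tr_\nu(a)=\Tr_\nu(h^pa)\in J\subset\mathfrak q$, which gives \eqref{eq:compat}.

The connected group $G\times\Gm$ preserves $J$, and hence $\mathfrak q$. The variety $Z=\Spec R/\mathfrak q$ has a dense open $G$-orbit $\tO'$, because $Y$ has finitely many $G$-orbits. This orbit is stable under $\Gm$. The map $Y\to\overline\OO$ is finite, so by \eqref{eq:etale} the orbit $\tO'$ is a cover of a nilpotent orbit. Let $2d'$ be its dimension and $\nu'$ its volume form. Since $\Gm$ acts on $\overline\OO$ by $t^2$, the form $\nu'$ has weight $2d'$. Since $J\neq0$, we have $d'<d$.

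By \eqref{eq:compat}, the map $\Tr_\nu$ induces a $p^{-1}$-linear map $\psi$ on $R/\mathfrak q$, and by localization on $\cO_{\tO'}$. By \eqref{eq:gen},
\[
 \psi=\Tr_{\nu'}(c\,\cdot\,)\quad\text{for a unique }c\in k[\tO'].
\]
Both $\psi$ and $\Tr_{\nu'}$ commute with $G(k)$. So $c$ is $G$-invariant, hence constant.

Let $f'$ be the restriction of $f$ to $\tO'$. Then $cf'$ has weight $2d(p-1)$, and $\Tr_{\nu'}(cf')=\psi(f')=1$. The analog of \eqref{eq:wt} for $\tO'$ now gives
\[
 \frac{2d(p-1)+2d'}{p}-2d'=0 .
\]
Thus $d=d'$, a contradiction. (The argument includes the case $d'=0$, where $\nu'=1$ and $\sC$ is the $p$-th root on $k$.)

Hence $J=R$, and $R$ is strongly $F$-regular. In particular, it is Cohen--Macaulay. Its canonical module is reflexive, and is trivialized by $\nu$ outside a subset of codimension at least $2$. So this module is free, and $R$ is Gorenstein. This proves part (2).

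\subsection{Vanishing on resolutions}\label{ss:res}
The rest is the standard vanishing argument for globally $F$-regular varieties \cite{Sm2}. Let $\pi\colon X\to Y$ be as in part (3). Since $Y$ is normal, $k[X]=R$, and $\pi$ is an isomorphism over an open subset of $\tO$ whose complement in $Y$ has codimension at least $2$. The ratio of $\nu$ to a generator of $\omega_X$ is a unit on this open subset, hence a unit of $R$. So $\nu$ generates $\omega_X$.

By \eqref{eq:gen}, applied to $\tO$ and to $X$, every $p^{-e}$-linear map $R\to R$ therefore extends to $\cO_X$. In particular, $X$ is split. For an ample line bundle $\mathcal M$, the splitting embeds $H^i(X,\mathcal M)$ in $H^i(X,\mathcal M^{p^r})$ for all $r$. By Serre's theorem,
\begin{equation}\label{eq:ample}
 H^i(X,\mathcal M)=0\qquad(i>0,\ \mathcal M\text{ ample}).
\end{equation}

Choose an effective ample divisor $D$ on $X$. Since $\pi$ is birational and $Y$ is affine, there is a nonzero $c\in H^0(X,\cO(-D))\subset R$. By part (2), there is a $p^{-e}$-linear map $\phi$ of $\cO_X$ with $\phi(c)=1$. Let $\mathrm{Fr}$ be the absolute Frobenius of $X$. The map $f\mapsto\phi(cf)$ is then a left inverse to the natural map $\cO_X\to\mathrm{Fr}^e_*\cO(D)$.

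Tensoring with $\cL$, we find that $H^i(X,\cL)$ embeds in $H^i(X,\cL^{p^e}(D))$. If $\cL$ is nef over $Y$, then $\cL^{p^e}(D)$ is ample, and \eqref{eq:ample} applies. This completes the proof of Theorem~\ref{main}. \qed

\subsection{Proof of Corollary~\ref{cor}}
The variety $G/P$ is a product of partial flag varieties of groups satisfying \eqref{eq:hyp}, and $\cL$ is an external product of dominant line bundles. By the K\"unneth formula, we may assume that $G$ satisfies \eqref{eq:hyp}.

Let $\fu_P$ be the Lie algebra of the unipotent radical of $P$. By (\ref{F1}), $X=T^*(G/P)$ is isomorphic to $G\times^P\fu_P$, and the natural map $X\to\g$ is projective. By Richardson's theorem \cite{Ri}, its image is the closure of a nilpotent orbit $\OO$ with $\dim\OO=2\dim\fu_P=\dim X$.

The $G$-orbit of any point of $X$ over $\OO$ therefore has dimension $\dim X$, so it is open and dense. By \eqref{eq:etale}, it is a cover $\tO$ of $\OO$. Since $X$ is normal, the map to $\overline\OO$ factors through a projective birational morphism $X\to\Spec k[\tO]$. The canonical bundle of a cotangent bundle is trivial. The bundle $\cL$ is globally generated on $G/P$, so its pullback to $X$ is nef. Now apply Theorem~\ref{main}(3). \qed

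\begin{rem}
Let $\mathcal D$ be any sheaf of twisted crystalline differential operators on $G/P$, in good characteristic. Its associated graded sheaf is $\Sym\mathcal T_{G/P}$. The case $\cL=\cO$ of the corollary thus gives $H^i(G/P,\mathcal D)=0$ for $i>0$, and shows that the associated graded ring of $H^0(G/P,\mathcal D)$ is $k[T^*(G/P)]$.
\end{rem}

\end{document}
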